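\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Exceptional Times and Adiabatic Diffusion for the Anderson Model with Ornstein--Uhlenbeck Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

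\begin{abstract}
We study the Anderson model on $\Z^d$ with a potential that evolves by independent stationary Ornstein--Uhlenbeck processes. In the regime of complete localization, we show that the times at which the spectrum is not pure point form a set of Hausdorff dimension $1/2$. We then run the potential at a small speed $\eps$ and prove that the diffusion constant of the Schr\"odinger equation has the exact order $\eps(\log\frac1\eps)^{2d+2}$. The lower bound holds in every dimension and at every disorder.
\end{abstract}

\section{Introduction}

Anderson \cite{An} discovered that a static random potential can stop a quantum particle from spreading. In arbitrary dimension, the mathematical theory of this effect goes back to the multiscale analysis of Fr\"ohlich and Spencer \cite{FS} and the fractional moment method of Aizenman and Molchanov \cite{AM}. Aizenman \cite{Ai} used the latter to bound the time evolution itself. The monograph of Aizenman and Warzel \cite{AW} gives a full account.

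A potential that fluctuates in time has the opposite effect. Pillet \cite{Pi} found a Feynman--Kac formula for Markovian potentials, and Kang and Schenker \cite{KS} used it to prove that wave packets then spread diffusively. It is a basic problem to understand how this diffusion disappears as one returns to the static model. Schenker \cite{Sc} solved it for a weak noise with fixed correlation time added to a localizing potential: the diffusion constant is of the order of the squared noise strength, as perturbation theory predicts. The other way back to the static model is the adiabatic limit, in which the fluctuations keep their size and become slow. To our knowledge the order of the diffusion constant in this limit has remained open in every dimension.

Let us fix the model and recall the standard facts that we need. Let $(e_x)$ be the canonical basis of $\ell^2(\Z^d)$, let $\Pi_x$ be the projection onto $e_x$, and let $\Delta$ be the adjacency operator of $\Z^d$. The Anderson operator is
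\[
H=H(v)=\Delta+\sum_{x\in\Z^d}v_x\Pi_x,
\]
where the $v_x$ are independent centered Gaussian variables of variance $\lambda^2>0$. Its spectrum is almost surely $\R$. We write $H_\Lambda$ for its restriction to $\Lambda\subset\Z^d$, $G_\Lambda=(H_\Lambda-E)^{-1}$ for the Green function at energy $E$, and $|x|$ for the maximum norm. Positive constants $c,C$ depend only on $d$ and $\lambda$, and may change from line to line.

\begin{defn}
The model is \textit{completely localized} if
\begin{equation}\label{DL}
\E\sup_{s\in\R}\left|\langle e_x,e^{-isH}e_0\rangle\right|\leqslant Ce^{-c|x|},\qquad x\in\Z^d.
\end{equation}
\end{defn}

\begin{rem}
This holds for all large $\lambda$ in every dimension, and for all $\lambda>0$ if $d=1$; see \cite{Ai} and \cite[Chapters 7, 10 and 12]{AW}. The estimates there concern bounded energy intervals. They are uniform at high energies (see Lemma \ref{FM}), so the energies in $[-R,R]$ contribute at most $CRe^{-c|x|}$ to (\ref{DL}). The other energies contribute at most $CR^{-2}$, and one optimizes over $R$.
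\end{rem}

For a finite set $\Lambda$ and an interval $J$, the estimates of Wegner \cite{We} and Minami \cite{Mi} state that
\begin{equation}\label{WM}
\PP(H_\Lambda\text{ has at least }k\text{ eigenvalues in }J)\leqslant C(|\Lambda||J|)^k,\qquad k=1,2.
\end{equation}

The adiabatic limit is delicate because localization is unstable. This is shown by the following theorem of Gordon \cite{Go} and of del Rio, Makarov and Simon \cite{DMS}.

\begin{thm}\label{Gordon}
Let $A$ be a self-adjoint operator and let $\Pi$ be the projection onto a cyclic vector of $A$. For a dense $G_\delta$ set of $a\in\R$, the operator $A+a\Pi$ has no eigenvalue in $\spec A$.
\end{thm}

For rank one perturbations of the localized Anderson model, del Rio, Jitomirskaya, Last and Simon \cite{DJLS} showed that the exceptional values of $a$ have Hausdorff dimension zero. The instability is caused by the hybridization of distant eigenfunctions whose energies cross. De Roeck, Elgart and Fraas \cite{DEF} identified it as the main obstacle to an adiabatic theory of disordered systems. They pointed out the lack of rigorous results beyond rank one, and they proved that hybridization occurs in dimension one.

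In this article all the values of the potential move at once, according to the stationary Ornstein--Uhlenbeck processes
\begin{equation}\label{OU}
dv_x(t)=-v_x(t)\,dt+\sqrt2\,\lambda\,dB_x(t),
\end{equation}
where the $B_x$ are independent Brownian motions. We measure the resulting instability in two ways.

Our first result concerns the frozen operators $H(v(t))$. Under complete localization, we show in the next section that the times at which continuous spectrum appears have Hausdorff dimension $1/2$, and so do the times at which no eigenvalue is left. This is the dimension of the zero set of a Brownian motion, whose role is played by the difference of two eigenvalues.

Our second and main result concerns the Schr\"odinger equation with Hamiltonian $H(v(\eps t))$. Under complete localization, we prove that its diffusion constant satisfies
\[
D(\eps)\asymp\eps\left(\log\frac1\eps\right)^{2d+2},\qquad\eps\to0.
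\]
The exponent has a heuristic explanation. When two energies cross, the particle has time to tunnel up to a distance $\ell\approx\log\frac1\eps$. This length is familiar from Landau--Zener arguments for driven localized systems; see \cite{KNS}, \cite{DH}, and also \cite{GIK} for Ornstein--Uhlenbeck noise. Within distance $\ell$ the energies have spacing $\ell^{-d}$. They move like Brownian motions, so a new crossing occurs after a time $\ell^{-2d}/\eps$, and it produces a jump of length $\ell$.

The result is a relative of Mott's law $\nu^2(\log\frac1\nu)^{d+1}$ for the conductivity at low frequency $\nu$, for which Klein, Lenoble and M\"uller \cite{KLM} proved an upper bound with exponent $d+2$. In our problem the upper and lower bounds match. The proof does not follow the particle through the crossings. It determines how small the Gaussian Sobolev norm of a correction to the position operator can be, if the corrected operator almost commutes with $H$.

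\section{Exceptional Times for Localization}

Throughout this section the model is completely localized. At each fixed time, $H(v(t))$ then has pure point spectrum almost surely. Consider the random sets
\begin{align*}
\mathcal T_0&=\{t\geqslant0:\ H(v(t))\text{ has no eigenvalue}\},\\
\mathcal T_1&=\{t\geqslant0:\ H(v(t))\text{ has some continuous spectrum}\}.
\end{align*}
Clearly $\mathcal T_0\subset\mathcal T_1$.

\begin{thm}\label{times}
Almost surely, $\mathcal T_0$ and $\mathcal T_1$ both have Hausdorff dimension $1/2$.
\end{thm}

For the upper bound we show that the time averaged states in growing boxes form a Cauchy sequence, unless two eigenvalues nearly coincide in infinitely many boxes. Put $\Lambda_L=\{|x|\leqslant L\}$ and
\[
q_L=\sup_s\left\|\one_{\{|x|\geqslant L\}}e^{-isH}e_0\right\|\leqslant1.
\]
By (\ref{DL}) and Duhamel's formula, for every $\Lambda\supset\Lambda_L$,
\begin{equation}\label{Duhamel}
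\E q_L\leqslant Ce^{-cL},\qquad\left\|(e^{-isH}-e^{-isH_\Lambda})e_0\right\|\leqslant2d|s|\,q_L.
\end{equation}
Let $\delta_L=e^{-\sqrt L}$. Gaussian tail bounds and the Borel--Cantelli lemma show that almost surely, for $n\in\{1,6\}$ and all large $L$,
\begin{equation}\label{modulus}
|v_x(t)-v_x(t')|\leqslant L\delta_L^{n}\quad\text{if }x\in\Lambda_L,\ t,t'\in[0,1],\ |t-t'|\leqslant\delta_L^{2n}.
\end{equation}
The following finite volume approximation has no exceptional times.

\begin{lem}\label{alltimes}
Almost surely, for all large $L$, all $t\in[0,1]$ and all $\Lambda\supset\Lambda_L$,
\[
\sup_{0\leqslant s\leqslant\delta_L^{-2}}\left\|\left(e^{-isH_\Lambda(v(t))}-e^{-isH_{\Lambda_L}(v(t))}\right)e_0\right\|\leqslant2d\,\delta_L.
\]
\end{lem}

\begin{proof}
Set
\[
m_L(t)=\sup_{0\leqslant s\leqslant\delta_L^{-2}}\left\|\one_{\{|x|=L\}}e^{-isH_{\Lambda_L}(v(t))}e_0\right\|.
\]
By (\ref{Duhamel}), $\E m_L(t)\leqslant C\delta_L^{-2}e^{-cL}$. Hence almost surely, for large $L$, we have $m_L\leqslant\delta_L^3/2$ on a grid of mesh $\delta_L^{12}$ in $[0,1]$. By (\ref{modulus}), $m_L$ varies by at most $\delta_L^{-2}L\delta_L^6$ on each interval of the grid. Thus $m_L\leqslant\delta_L^3$ on $[0,1]$. Duhamel's formula bounds the supremum in the lemma by $2d\,\delta_L^{-2}m_L(t)$.
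\end{proof}

\begin{proof}[Proof of Theorem \ref{times}]
\textit{Upper bound.} Let $\mathcal R_L$ be the set of $t\in[0,1]$ at which two eigenvalues of $H_{\Lambda_L}(v(t))$, counted with multiplicity, are within distance $\delta_L$. Cover $[0,1]$ by consecutive intervals of length $\delta_L^2$. If one of them meets $\mathcal R_L$, then by (\ref{modulus}) two eigenvalues are within distance $3L\delta_L$ at its left endpoint. At a fixed time the spectrum lies in $[-L,L]$ except with probability $Ce^{-cL^2}$, so by (\ref{WM}) this event has probability at most $CL^{2d+2}\delta_L$. Since
\[
\sum_L\delta_L^{-2}\cdot L^{2d+2}\delta_L\cdot\delta_L^{2\alpha}<\infty\qquad\text{for }\alpha>1/2,
\]
the set $\limsup_L\mathcal R_L$ almost surely has dimension at most $1/2$.

Fix $t\in[0,1]$ outside this set. For the potential $v(t)$, define
\[
\rho_\Lambda^S=\frac1S\int_0^Se^{-isH_\Lambda}\Pi_0e^{isH_\Lambda}\,ds,\qquad\rho_L=\lim_{S\to\infty}\rho_{\Lambda_L}^S.
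\]
For large $L$ all eigenvalue gaps exceed $\delta_L$. Expanding in eigenvectors gives $\|\rho^S_{\Lambda_L}-\rho_L\|_{\HS}\leqslant2/(S\delta_L)$. We use this for $L$ and $L+1$ with $S=S_L=\delta_L^{-2}$, and combine it with Lemma \ref{alltimes}. In trace norm we obtain
\[
\|\rho_{L+1}-\rho_L\|_{\mathrm{tr}}+\|\rho^{S_L}_{\Z^d}-\rho_L\|_{\mathrm{tr}}\leqslant CL^d\delta_L.
\]
The right side is summable, so $\rho_{\Z^d}^{S_L}$ converges in trace norm. By the RAGE theorem \cite[Chapter 2]{AW}, the continuous component of $e_0$ has squared norm
\[
\lim_{R\to\infty}\lim_{S\to\infty}\operatorname{tr}\left(\one_{\{|x|>R\}}\rho^S_{\Z^d}\right)=0.
\]
The same argument applies to every $e_x$ and every unit time interval. Hence $\dim\mathcal T_1\leqslant1/2$.

\textit{Lower bound.} Since $H$ has pure point spectrum, $e_0$ is almost surely cyclic for $H$; this is a theorem of Simon \cite{Si} (see also \cite{JL}). Write $v=(v_0,v')$. By Theorem \ref{Gordon}, for almost every $v'$ there is $a\in[0,1]$ such that $H(a,v')$ has no eigenvalue. The set of such pairs $(a,v')$ is Borel, by Wiener's formula for the atoms of a measure.

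Condition on the path $v'(\cdot)$. By Fubini's theorem, measurable selection and Lusin's theorem, there are a compact set $F\subset[0,1]$ of measure at least $1/2$ and a continuous function $a:F\to[0,1]$ such that
\[
\{t\in F:\ v_0(t)=a(t)\}\subset\mathcal T_0.
\]
We apply the second moment method, as in \cite{ABPR}, to the measures
\[
\mu_n(dt)=n\,\one_F(t)\one_{\{|v_0(t)-a(t)|\leqslant1/n\}}\,dt.
\]
Their expected mass is at least $c$. The density of $(v_0(s),v_0(t))$ is at most $C|t-s|^{-1/2}$. So for $0\leqslant\alpha<1/2$, the expectation of $\iint|t-s|^{-\alpha}\mu_n(ds)\mu_n(dt)$ is bounded in $n$. With a probability bounded below independently of $\alpha$, a subsequence of $\mu_n$ therefore converges to a nonzero measure of finite $\alpha$-energy, carried by $\{t\in F:v_0(t)=a(t)\}$. Thus $\dim(\mathcal T_0\cap[0,1])\geqslant1/2$ with positive probability. Since $v(\cdot)$ is mixing, $\dim\mathcal T_0\geqslant1/2$ almost surely.
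\end{proof}

\section{The Diffusion Constant in the Adiabatic Limit}

We turn to the motion of the particle. For $0<\eps\leqslant1$, let $U_t$ be the unitary solution of
\[
i\partial_tU_t=H(v(\eps t))U_t,\qquad U_0=1.
\]
It is constructed by removing the diagonal phase $\exp(-i\int_0^tv(\eps s)ds)$ and summing the Dyson series in $\Delta$. This gives the deterministic bound $|U_t(x,y)|\leqslant e^{t\Delta}(x,y)$, which justifies the sums involving $U_t$ below.

\begin{defn}
The \textit{diffusion constant} is
\begin{equation}\label{defD}
D(\eps)=\lim_{t\to\infty}\frac1{2t}\,\E\sum_{x\in\Z^d}x_1^2\,|U_t(x,0)|^2.
\end{equation}
\end{defn}

The main result of the article is the following.

\begin{thm}\label{main}
Let $d\geqslant1$ and $\lambda>0$. The limit (\ref{defD}) exists, and for all small $\eps$,
\[
D(\eps)\geqslant c\,\eps\left(\log\frac1\eps\right)^{2d+2}.
\]
If the model is completely localized, then for all small $\eps$ we also have
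\[
D(\eps)\leqslant C\,\eps\left(\log\frac1\eps\right)^{2d+2}.
\]
\end{thm}

The proof has three parts. Proposition \ref{reduction} reduces the theorem to a problem about the static operator $H$. Propositions \ref{upper} and \ref{lower} give matching bounds for that problem.

A random matrix $A(x,y;v)$ is \textit{covariant} if $A(x+z,y+z;v)=A(x,y;v_{\cdot+z})$. Let $\K$ be the Hilbert space of covariant matrices with
\[
\|A\|_0^2=\E\|Ae_0\|^2<\infty.
\]
We often use the \textit{mass transport} identity $\E\sum_xF(x,0)=\E\sum_xF(0,x)$, valid for covariant $F\geqslant0$. It gives $\|A^*\|_0=\|A\|_0$. Hence multiplication by a covariant unitary, on either side, preserves the norm.

Write $\partial_z=\partial/\partial v_z$. Let $N=\sum_z(-\lambda^2\partial_z^2+v_z\partial_z)$ be the number operator, acting on each matrix entry, so that $-N$ generates (\ref{OU}). Let $\K_1$ be its form domain, with
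\[
\|\nabla A\|_0^2=\lambda^2\,\E\sum_z\|(\partial_zA)e_0\|^2=\lambda^2\,\E\|\partial_0A\|_{\HS}^2,\qquad\|A\|_1^2=\|A\|_0^2+\|\nabla A\|_0^2.
\]
The space $\mathcal P$ of covariant matrices of finite range with polynomial entries is a core for $N$.

The operator $\LL A=[H,A]$ is symmetric on $\K$. It is the sum of $[\Delta,\cdot]$, which is bounded and commutes with $N$, and of multiplication of $A(x,y)$ by $v_x-v_y$. The latter splits as $\LL_++\LL_-$, where $\LL_\pm$ changes the order of the Wiener chaos by $\pm1$. The usual bounds for creation and annihilation operators give
\begin{equation}\label{relative}
\|\LL_\pm A\|_0+\|\LL A\|_0\leqslant C\|A\|_1.
\end{equation}
Finally, let $X$ be multiplication by $x_1$, and put $j=[H,X]=[\Delta,X]$. This is a bounded, real and antisymmetric matrix, and
\[
[H,X+g]=j+\LL g,\qquad g\in\K_1.
\]

The next proposition rests on Pillet's formula \cite{Pi}, as do \cite{KS} and \cite{Sc}. It is a version of the variational principles for non-reversible diffusions; compare \cite{FP}.

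\begin{prop}\label{reduction}
The limit $D=D(\eps)$ exists and has the following properties.

(1) For every real $g\in\K_1$,
\[
\sqrt D\leqslant\sqrt\eps\,\|\nabla g\|_0+C\eps^{-1/2}\|j+\LL g\|_0.
\]

(2) There is a real symmetric $g\in\K_1$ such that
\[
\|g\|_1\leqslant C\sqrt{D/\eps},\qquad\|j+\LL g\|_0\leqslant C\sqrt D.
\]
\end{prop}

\begin{proof}
By the Markov property,
\[
P_tA=\E\left[U_t^*A(v(\eps t))U_t\mid v(0)\right]
\]
defines a contraction semigroup on $\K$, which preserves Hermitian matrices. By It\^o's formula it is strongly continuous and its generator equals $i\LL-\eps N$ on $\mathcal P$. By (\ref{relative}), $\LL$ is $N$-bounded with relative bound zero. So $i\LL-\eps N$ is maximal dissipative on the domain of $N$, with core $\mathcal P$, and it is the generator.

We have $U_t^*XU_t-X=\int_0^tU_s^*(ij)U_s\,ds$. Stationarity and unitary invariance of the inner product give
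\begin{equation}\label{GK}
\E\|XU_te_0\|^2=2\operatorname{Re}\int_0^t\!\!\int_0^{t'}\langle ij,P_s(ij)\rangle\,ds\,dt'.
\end{equation}

We next solve the Poisson equation. Let $0\leqslant\eta\leqslant1$, and suppose that $h$ lies in the domain of $N$ and satisfies
\begin{equation}\label{Poisson}
(\eta+\eps N-i\LL)h=ij,\qquad\E h(0,0)=0.
\end{equation}
The matrix $\bar h=\E h$ is translation invariant, so it commutes with $\Delta$. Its diagonal vanishes. Hence $b=\LL\bar h$ lies in the first chaos and $\|b\|_0^2=2\lambda^2\|\bar h\|_0^2$. Pairing (\ref{Poisson}) with $b$ gives
\[
i\|b\|_0^2=(\eta+\eps)\langle b,h-\bar h\rangle-i\langle b,\LL(h-\bar h)\rangle.
\]
By (\ref{relative}) and the Gaussian Poincar\'e inequality, it follows that
\begin{equation}\label{coercive}
\|h\|_1\leqslant C\|\nabla h\|_0.
\end{equation}
Pairing (\ref{Poisson}) with $h$ gives $\eps\|\nabla h\|_0^2\leqslant\|j\|_0\|h\|_0$, and so $\|h\|_1\leqslant C/\eps$.

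For $\eta>0$, the matrix $h_\eta=\int_0^\infty e^{-\eta s}P_s(ij)\,ds$ is Hermitian and solves (\ref{Poisson}). The second condition follows by pairing the equation with the identity matrix. By the last estimate and the equation, $h_\eta$ and $Nh_\eta$ stay bounded as $\eta\to0$. A weak limit $h$ is a Hermitian solution of (\ref{Poisson}) with $\eta=0$.

Now $\int_0^{t'}P_s(ij)\,ds=h-P_{t'}h$. By the mean ergodic theorem, the time averages of $P_{t'}h$ converge to an invariant vector. This vector is orthogonal to the range of the generator, and in particular to $ij$. So (\ref{GK}) shows that $D$ exists and
\[
D=\operatorname{Re}\langle ij,h\rangle=\eps\|\nabla h\|_0^2.
\]
Write $h=h_1+ih_2$, with $h_1$ real symmetric and $h_2$ real antisymmetric. Then
\[
\eps Nh_1=-\LL h_2,\qquad j+\LL h_1=\eps Nh_2,\qquad D=\langle j,h_2\rangle.
\]

For real $g\in\K_1$, these equations and (\ref{coercive}) give
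\[
D=\langle j+\LL g,h_2\rangle+\eps\langle g,Nh_1\rangle\leqslant\left(C\|j+\LL g\|_0+\eps\|\nabla g\|_0\right)\sqrt{D/\eps},
\]
which proves (1). For (2), take $g=e^{-\eps N}h_1$. The bound on $\|g\|_1$ follows from (\ref{coercive}). Since $e^{-\eps N}\LL_\pm=e^{\mp\eps}\LL_\pm e^{-\eps N}$ and $e^{-\eps N}j=j$, we have
\[
j+\LL g=\eps Ne^{-\eps N}h_2+\sum_\pm(1-e^{\mp\eps})\LL_\pm g.
\]
The norm of the right side is at most $\sqrt\eps\,\|\nabla h_2\|_0+C\eps\|g\|_1\leqslant C\sqrt D$.
\end{proof}

For the upper bound we construct a corrected position operator. At each energy we flatten the function $x_1$ on the clusters of resonant boxes. The energy resolution is chosen so that these clusters are subcritical, in the spirit of the percolation picture of hopping conduction \cite{AHL}.

\begin{prop}\label{upper}
Suppose that the model is completely localized. For every integer $\ell\geqslant1$ there is a real $g\in\K_1$ such that
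\[
\|\nabla g\|_0\leqslant C\ell^{d+1},\qquad\|j+\LL g\|_0\leqslant Ce^{-c\ell}.
\]
\end{prop}

\begin{proof}
Put $w=\kappa\ell^{-d}$, where $\kappa\in(0,1)$ is a small constant fixed below.

\textit{Resonant clusters.} Partition $\Z^d$ into a grid of cubes of side $\ell$. We give the grid a uniform random shift, independent of $v$, so that everything below is covariant. At the end we average $g$ over the shift, which does not increase either norm.

Fix $E\in\R$. For a cube $Q$, let $Q^+$ be the concentric cube of side $3\ell$, and put
\[
r_Q=w^{-1}\dist(E,\spec H_{Q^+}).
\]
Join two cubes with a common face if both have $r_Q\leqslant\theta$, and call the components $\theta$-clusters. Let $y^\theta(x)$ be the infimum of the first coordinate over the $\theta$-cluster containing $x$. Define
\[
u^\theta(x)=\max\{y^\theta(x)-x_1,-\ell^2\},\qquad u_E(x)=\int_1^2u^\theta(x)\,d\theta\in[-\ell^2,0].
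\]

Consider the cubes with $r_Q<3$ or $0\in Q^+$. Let $Z_E$ be $\ell$ times the number of cubes in their component containing the origin. Then $Z_E$ does not depend on $v_0$. By (\ref{WM}), $\PP(r_Q<3)\leqslant C\kappa$, and these events are independent for disjoint $Q^+$. Counting connected sets of cubes, we can fix $\kappa$ so that
\begin{equation}\label{Peierls}
\PP(Z_E\geqslant n\ell)\leqslant Ce^{-n},\qquad n\geqslant1,\ E\in\R.
\end{equation}

For $\theta<3$ we have $-Z_E\leqslant u^\theta(0)\leqslant0$. If $v$ changes by at most $aw$ in the supremum norm, each $r_Q$ changes by at most $a$. The new value of $u^\theta$ then lies between the old values of $u^{\theta+a}$ and $u^{\theta-a}$. Integrating in $\theta$, we see that $u_E(0)$ changes by at most $a\ell^2$, and by at most $aZ_E$ if $a<1$. Thus $u_E$ is Lipschitz in $v$, and almost surely
\begin{equation}\label{ubounds}
|u_E(0)|\leqslant Z_E,\qquad\sum_z|\partial_zu_E(0)|\leqslant Z_E/w.
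\end{equation}

\textit{An averaging estimate.} Let $R=(H-E-iw)^{-1}$ and
\[
\nu_E=w\|Re_0\|^2=\operatorname{Im}R(0,0).
\]
We claim that if the variables $F_E\geqslant0$ do not depend on $v_0$, then
\begin{equation}\label{average}
\int_\R\E[F_E\nu_E]\,dE\leqslant C\sup_E\left(\E F_E^4\right)^{1/4}.
\end{equation}
Indeed, $R(0,0)=(v_0-\zeta)^{-1}$, where $\zeta$ does not depend on $v_0$ and $\operatorname{Im}\zeta>0$. So the average of $\nu_E$ over $v_0$ is at most $C$. H\"older's inequality then gives $\E[F_E\nu_E]\leqslant C(\E F_E^4)^{1/4}(\E\nu_E)^{3/4}$. The function $\pi^{-1}\E\nu_E$ is the convolution of the averaged spectral measure of $e_0$, which has a finite second moment, with a Cauchy density of width $w\leqslant1$. Hence $\int(1+|E|)^{1/2}\E\nu_E\,dE\leqslant C$. A second use of H\"older's inequality gives $\int(\E\nu_E)^{3/4}dE\leqslant C$, and (\ref{average}) follows.

\textit{The correction.} Let $f(a)=w^{-1/2}\chi(a/w)$, where $\chi$ is smooth, real, even, supported in $[-1,1]$, and $\int\chi^2=1$. Then
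\[
(W\psi)(E)=f(H-E)\psi
\]
defines an isometry from $\ell^2(\Z^d)$ into $L^2(\R;\ell^2(\Z^d))$. By Plancherel's theorem, every bounded operator $A$ on $\ell^2(\Z^d)$ satisfies
\[
W^*AW=\int k(s)\,e^{isH}Ae^{-isH}\,ds,
\]
where $k=|\hat f|^2$ is an even probability density with $\int s^2k(s)\,ds\leqslant Cw^{-2}$. Let $u$ denote multiplication by $u_E(x)$. Put
\[
X_s=e^{isH}Xe^{-isH}-X=i\int_0^se^{is'H}je^{-is'H}\,ds',
\]
and define
\[
g=g_1+g_2,\qquad g_1=\int k(s)X_s\,ds,\qquad g_2=W^*uW.
\]
Both terms are bounded real matrices whose entries are Lipschitz in each $v_z$. Since $j+\LL X_s=e^{isH}je^{-isH}$ and $W$ commutes with $H$,
\begin{equation}\label{commutator}
j+\LL g=W^*[\Delta,X+u]W.
\end{equation}

\textit{The gradient.} By (\ref{DL}), $\|X_s\|_0^2=\E\|Xe^{-isH}e_0\|^2\leqslant C$. Moreover,
\[
\partial_0X_s=i\int_0^se^{is'H}[\Pi_0,X_{s-s'}]e^{-is'H}\,ds'.
\]
Taking Hilbert--Schmidt norms gives $\|\nabla X_s\|_0\leqslant C|s|$. Hence $\|\nabla g_1\|_0\leqslant C/w$.

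For $g_2$ we need the bounds
\begin{equation}\label{fbounds}
\|f(H-E)e_0\|^2\leqslant C\nu_E,\qquad\sum_z\|\partial_zf(H-E)e_0\|^2\leqslant Cw^{-2}\nu_E.
\end{equation}
The first follows from the spectral theorem. For the second, put $f_1(a)=(a-iw)f(a)$. Then $f(H-E)=f_1(H-E)R$, and so
\[
\partial_zf(H-E)=(\partial_zf_1(H-E))R-f(H-E)\Pi_zR.
\]
Duhamel's formula gives $\sum_z\|(\partial_ze^{-isH})\psi\|^2\leqslant s^2\|\psi\|^2$. By Fourier inversion it follows that $\sum_z\|(\partial_zf_1(H-E))\psi\|^2\leqslant Cw^{-1}\|\psi\|^2$. Since also $\|f\|_\infty^2\leqslant Cw^{-1}$, taking $\psi=Re_0$ proves (\ref{fbounds}).

The product rule gives $\|\partial_0g_2\|_{\HS}\leqslant2\|u\,\partial_0W\|_{\HS}+\|(\partial_0u)W\|_{\HS}$. By mass transport, (\ref{ubounds}) and (\ref{fbounds}),
\begin{align*}
\|\nabla g_2\|_0^2&\leqslant C\int\E\Big[u_E(0)^2\sum_z\|\partial_zf(H-E)e_0\|^2\Big]dE\\
&\quad+C\int\E\Big[\sum_z(\partial_zu_E(0))^2\,\|f(H-E)e_0\|^2\Big]dE\\
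&\leqslant Cw^{-2}\int\E[Z_E^2\nu_E]\,dE.
\end{align*}
By (\ref{Peierls}) and (\ref{average}), this is at most $C\ell^2w^{-2}$. Thus $g\in\K_1$ and $\|\nabla g\|_0\leqslant C\ell^{d+1}$.

\textit{The commutator.} Let $O=O_E$ be the union of the cubes that have $r_Q>1$ or belong to a $2$-cluster of more than $\ell$ cubes. Two neighbouring sites outside $O$ lie in the same $\theta$-cluster for all $\theta\in[1,2]$, and the truncation at $-\ell^2$ is inactive there. So $x_1+u_E(x)$ takes the same value at both sites. The matrix $M=[\Delta,X+u_E]$ therefore satisfies
\[
M=M\one_O+\one_OM\one_{O^c},\qquad\|M\|\leqslant C\ell^2.
\]
We insert this in (\ref{commutator}) and take the adjoint of the second term. Mass transport gives
\[
\|j+\LL g\|_0^2\leqslant C\ell^4\int\E\left[\one_{O_E}(0)\,\|f(H-E)e_0\|^2\right]dE.
\]
Let $Q$ be the cube containing $0$. If $0\in O_E$, then $Z_E>\ell^2$ or $r_Q>1$. The first event contributes at most $Ce^{-c\ell}$ to the integral, by (\ref{Peierls}), (\ref{average}) and (\ref{fbounds}). On the second event $f(H_{Q^+}-E)=0$. By Plancherel's theorem and (\ref{Duhamel}), it contributes at most
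\[
\int k(s)\,\E\left\|(e^{-isH}-e^{-isH_{Q^+}})e_0\right\|^2ds\leqslant Cw^{-2}e^{-c\ell}.
\]
The powers of $\ell$ are absorbed by decreasing $c$.
\end{proof}

From here on we do not assume complete localization. The lower bound uses only high energies, where localization holds for every $\lambda$ by the following result of Aizenman and Molchanov \cite{AM}.

\begin{lem}\label{FM}
There is $E_0>0$ such that, for $|E|\geqslant E_0$, finite $\Lambda$ and $x,y\in\Lambda$,
\[
\E|G_\Lambda(x,y)|^{1/2}\leqslant Ce^{-|x-y|}.
\]
\end{lem}

\begin{proof}
Denote the left side by $m(y)$. It is bounded by the a priori estimate of \cite{AM}. As a function of $v_y$, the entry $G_\Lambda(x,y)$ has the form $\alpha/(v_y-\zeta)$. Both $\E|v_y-\zeta|^{-1/2}$ and $\E[|v_y-\zeta|^{-1/2};|v_y|\leqslant1]$ are comparable to $(1+|\zeta|)^{-1/2}$. The equation $G_\Lambda(H_\Lambda-E)=1$ therefore gives
\[
c(|E|-1)^{1/2}m(y)\leqslant\one_{\{y=x\}}+\sum_{y'\sim y}m(y').
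\]
For large $|E|$, iterating this inequality proves the lemma.
\end{proof}

Fix $I=[E_0,E_0+1]$. Let $\mathbf P$ and $\mathbf E$ denote probability and expectation when $E$ is uniform on $I$ and independent of $v$.

Let $x\in S\subset\Lambda$ with $\Lambda$ finite. Extending $G_{\Lambda\setminus S}$ by zero, we associate with $(\Lambda,S,x)$ the vector and the \textit{self-energy}
\begin{equation}\label{selfenergy}
\varphi=e_x-G_{\Lambda\setminus S}\Delta e_x,\qquad\sigma=E+\langle\Delta e_x,G_{\Lambda\setminus S}\Delta e_x\rangle=E-(\Delta\varphi)(x).
\end{equation}
They depend only on $E$ and on the potential in $\Lambda\setminus S$. The vector $\varphi$ agrees with $e_x$ on $S$. The vector $(H-E)\varphi$ vanishes on $\Lambda\setminus S$ and equals $v_x-\sigma$ at $x$. By Lemma \ref{FM},
\begin{equation}\label{phidecay}
\E|\varphi(y)|^{1/2}\leqslant Ce^{-|x-y|},\qquad E\in I.
\end{equation}
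We can thus fix a constant $B$ such that, for every such triple and every $E\in I$,
\begin{equation}\label{admissible}
\PP(\|\varphi\|\leqslant B,\ |\sigma|\leqslant B)\geqslant3/4.
\end{equation}
Put $J=[-B-2,B+2]$.

We need three lemmas. The first says that, after averaging over the energy, setting a coordinate of $v$ equal to a self-energy costs only a constant factor. When two sites $x\neq x'$ are specified, we write $F(u,u')$ for the value of a function $F(v)$ with $v_x,v_{x'}$ replaced by $u,u'$.

\begin{lem}\label{pinning}
Let $\sigma$ be any self-energy for which $x,x'\notin\Lambda\setminus S$. For every measurable $F\geqslant0$,
\[
\mathbf E\left[\one_J(\sigma)\left(F(\sigma,v_{x'})+\int_J\big(F(\sigma,u)+F(u,\sigma)\big)\,du\right)\right]\leqslant C\,\E F.
\]
\end{lem}

\begin{proof}
By (\ref{selfenergy}), $\sigma=E-\sum_kc_k/(E-E_k)$, with finitely many $c_k\geqslant0$ and $E_k\in\R$ that do not depend on $v_x,v_{x'}$. Boole's theorem \cite{Bo} states that every map of this form preserves Lebesgue measure on $\R$. It remains to note that the Gaussian density is bounded below on $J$.
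\end{proof}

The second lemma is a lower bound on tunnelling. For non-adjacent $x,x'\in\Lambda$ and $S=\{x,x'\}$, put
\[
\tau=-\langle\Delta e_{x'},G_{\Lambda\setminus S}\Delta e_x\rangle.
\]
This is the off-diagonal entry of the Schur complement of $H_\Lambda-E$ on $S$. It is the tunnelling amplitude of the theory of resonances; see \cite[Chapter 15]{AW}. The point of the lemma is that the bound depends on the distance between the two sites and not on the volume of $\Lambda$.

\begin{lem}\label{tunnel}
Let $\pi$ be a shortest lattice path from $x$ to $x'$, with $n\geqslant2$ steps. Suppose that $\Lambda$ contains all sites within graph distance $2$ of $\pi$. Then $\E|\tau|^{-1/4}\leqslant C^n$ for all $E\in I$.
\end{lem}

\begin{proof}
Let $p$ be a polynomial in $k$ of the variables $v_z$, affine in each of them, in which the product of all $k$ variables has coefficient $\pm1$. Integrating one variable at a time gives
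\begin{equation}\label{multiaffine}
\E|p|^{-1/2}\leqslant C^k.
\end{equation}

Let $V$ and $V'$ be the sets of sites at graph distance at most $1$ and exactly $2$ from $\pi$. Let $G'$ be the $V'\times V'$ block of $G_{\Lambda\setminus V}$. The Schur complement of $H_\Lambda-E$ on $V$ is
\[
M=H_V-E-\one_V\Delta G'\Delta\one_V.
\]
Writing $M[\cdot,\cdot]$ for a submatrix with given rows and columns, we have
\[
|\tau|=\frac{|\det M[V\setminus\{x\},V\setminus\{x'\}]|}{|\det M[V\setminus S,V\setminus S]|}.
\]

Regard the determinant in the numerator as a polynomial in $v_z$, $z\in V\setminus\pi$. Its top coefficient is $\pm\det M[\pi\setminus\{x\},\pi\setminus\{x'\}]$. On $\pi\times\pi$ the matrix $M$ equals $H_\pi-E$, which is tridiagonal with off-diagonal entries $1$. So this coefficient is $\pm1$, and (\ref{multiaffine}) applies conditionally on the other variables.

For the denominator we use the inequality
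\[
\det(1+|A_1+A_2|)\leqslant\det(1+|A_1|)\det(1+|A_2|),
\]
valid for all square matrices \cite{SS}. Since $G'$ is real symmetric, it gives
\begin{align*}
|\det M[V\setminus S,V\setminus S]|&\leqslant C^n\,|\det(1+iG')|\prod_{z\in V}(1+|v_z|)\\
&\leqslant C^n\sum_{V''\subset V'}|\det G'[V'',V'']|\prod_{z\in V}(1+|v_z|).
\end{align*}
The reciprocal of $\det G'[V'',V'']$ is
\[
\det(H_{\Lambda\setminus V}-E)\big/\det(H_{\Lambda\setminus(V\cup V'')}-E),
\]
to which (\ref{multiaffine}) applies in the variables $v_z$, $z\in V''$. Also, $G'$ is independent of the potential on $V$. So the square root of the denominator has expectation at most $C^n$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The third lemma finds, in a cube of side $\ell$, a site that is within about $\ell^{-d}$ of resonance. Let $\ell=m^2$ with $m$ a large integer. Partition $Q=[0,\ell)^d\cap\Z^d$ into $m^d$ cubes of side $m$. A site $x$ of such a cube $\Gamma$ is \textit{central} if its distance from $\Gamma^c$ is at least $m/4$. For a central site, let $\varphi_x,\sigma_x$ be associated with $(\Gamma,\{x\},x)$. We call $x$ \textit{admissible} if moreover $\|\varphi_x\|\leqslant B$ and $|\sigma_x|\leqslant B$. Put
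\[
\eta=\min\{|v_x-\sigma_x|:\ x\in Q\text{ admissible}\},\qquad\min\emptyset=\infty.
\]

\begin{lem}\label{selection}
There is a constant $c_0\in(0,1)$ such that, with $a_*=c_0m^{-d}$,
\[
\PP(\eta>a)\leqslant\exp(-ca\ell^d),\qquad0<a\leqslant a_*,\ E\in I.
\]
\end{lem}

\begin{proof}
For a central site $x\in\Gamma$, let $\mathcal A_x$ be the event that $x$ is admissible, $\dist(E,\spec H_{\Gamma\setminus\{x\}})>2a$, and $|v_x-\sigma_x|\leqslant a$. The first two conditions do not involve $v_x$. By (\ref{admissible}) and (\ref{WM}), they hold together with probability at least $1/2$ if $c_0$ is small. Hence $\PP(\mathcal A_x)\geqslant ca$.

Let $P$ be the spectral projection of $H_\Gamma$ for $[E-2a,E+2a]$. On $\mathcal A_x$ it has rank at most one, by interlacing. Since $\|(H_\Gamma-E)\varphi_x\|\leqslant a$, we also have $\|(1-P)\varphi_x\|\leqslant1/2$. As $\varphi_x(x)=1$, this forces $\|Pe_x\|\geqslant1/(2B)$. So at most $4B^2$ of the events $\mathcal A_x$, $x\in\Gamma$, occur together, and their union has probability at least $cam^d$. The lemma follows because the $m^d$ cubes are independent.
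\end{proof}

We can now show that Proposition \ref{upper} is sharp. The idea is to select a nearly resonant state in $Q$ and another in a translate of $Q$. By covariance, the values of $X+g$ on them differ on average by at least $\ell$. A change of order $\ell^{-d}$ in two coordinates of $v$ brings the states into resonance. If $X+g$ almost commutes with $H$, its two values must then agree.

\begin{prop}\label{lower}
There is a constant $A$ such that, for all large perfect squares $\ell$ and all real symmetric $g\in\K_1$,
\[
\ell\leqslant C\ell^{-d}\|g\|_1+e^{A\ell}\|j+\LL g\|_0.
\]
\end{prop}

\begin{proof}
By (\ref{relative}) and density, we may assume that $g\in\mathcal P$. Put $Y=X+g$ and $r=[H,Y]=j+\LL g$.

\textit{Two selected states.} Let $Q'$ be the translate of $Q$ by $2\ell$ in the first coordinate. Define central sites, admissible sites and $\eta'$ for $Q'$ by translation. On $\{\eta\leqslant a_*\}$, select the lexicographically first site $x$ attaining $\eta$, and set
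\[
\xi=\langle\varphi_x,ge_x\rangle,\qquad\text{with }v_x\text{ replaced by }\sigma_x\text{ in }g.
\]
On $\{\eta>a_*\}$, set $\xi=0$. Define $x'\in Q'$ and $\xi'$ in the same way. Covariance of $g$ and Lemma \ref{pinning}, summed over the possible values of $x$, give
\begin{equation}\label{stationary}
\mathbf E\xi=\mathbf E\xi',\qquad\mathbf E\xi^2=\mathbf E\xi'^2\leqslant C\ell^d\|g\|_0^2.
\end{equation}

\textit{A good event.} Let $\Lambda=\{|z|\leqslant\ell^2\}$. For any central sites $x\in Q$ and $x'\in Q'$, let $S=\{x,x'\}$. Let $\tilde\varphi,\tilde\sigma$ and $\tilde\varphi',\tilde\sigma'$ be associated with $(\Lambda,S,x)$ and $(\Lambda,S,x')$. Then
\begin{equation}\label{twosite}
\begin{aligned}
(H-E)\tilde\varphi&=(v_x-\tilde\sigma)e_x+\tau e_{x'}+\beta,&\beta&=\one_{\Lambda^c}\Delta\tilde\varphi,\\
(H-E)\tilde\varphi'&=(v_{x'}-\tilde\sigma')e_{x'}+\tau e_x+\beta',&\beta'&=\one_{\Lambda^c}\Delta\tilde\varphi'.
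\end{aligned}
\end{equation}
These vectors and self-energies, and $\tau$, do not depend on $v_x,v_{x'}$. If $\Gamma$ is the small cube containing $x$, then
\[
\tilde\varphi-\varphi_x=-G_{\Lambda\setminus S}\one_{\Gamma^c}\Delta\varphi_x,\qquad|\tilde\sigma-\sigma_x|\leqslant2d\|\tilde\varphi-\varphi_x\|.
\]
By (\ref{phidecay}), we have $\E\|\one_{\Gamma^c}\Delta\varphi_x\|^{1/2}\leqslant Ce^{-cm}$ and $\E\|\beta\|^{1/2}\leqslant Ce^{-c\ell^2}$. By (\ref{WM}), $\PP(\|G_{\Lambda\setminus S}\|>t)\leqslant C|\Lambda|/t$.

We combine these bounds with Lemma \ref{tunnel} and a union bound over the pairs $(x,x')$. We find constants $A_0,c_1>0$ and an event $\mathcal G$, with $\mathbf P(\mathcal G^c)\leqslant Ce^{-cm}$, on which every pair satisfies
\begin{equation}\label{good}
\begin{gathered}
|\tau|\geqslant e^{-A_0\ell},\qquad\|\beta\|+\|\beta'\|\leqslant\delta:=e^{-(A_0+1)\ell},\\
\|\tilde\varphi-\varphi_x\|+\|\tilde\varphi'-\varphi_{x'}\|+|\tilde\sigma-\sigma_x|+|\tilde\sigma'-\sigma_{x'}|\leqslant\gamma:=e^{-c_1m}.
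\end{gathered}
\end{equation}
By Lemma \ref{selection}, we may also require $\eta,\eta'\leqslant a_*$ on $\mathcal G$.

To collect the error terms, put
\[
\Theta=\|Y\one_\Lambda\|_{\HS}^2+\sum_z\|(\partial_zg)\one_\Lambda\|_{\HS}^2,\qquad\Psi=\|r\one_\Lambda\|_{\HS}^2.
\]
Summing over all pairs of central sites, define $T_1,T_2\geqslant0$ by
\begin{align*}
T_1^2&=\sum_{x,x'}\int_J\Big(\one_J(\sigma_{x'})\Theta(u,\sigma_{x'})+\one_J(\tilde\sigma)\Theta(\tilde\sigma,u)\Big)du,\\
T_2^2&=\sum_{x,x'}\one_J(\tilde\sigma)\int_J\Psi(\tilde\sigma,u)\,du.
\end{align*}
Lemma \ref{pinning} and covariance give
\begin{equation}\label{errors}
\mathbf ET_1\leqslant\ell^C(1+\|g\|_1),\qquad\mathbf ET_2\leqslant\ell^C\|r\|_0.
\end{equation}

\textit{The identity at resonance.} Work on $\mathcal G$, and let $x,x'$ be the selected sites. Define
\[
p(u,u')=\langle\varphi_x,g(u,u')e_x\rangle,\qquad p'(u,u')=\langle\varphi_{x'},g(u,u')e_{x'}\rangle.
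\]
Thus $\xi=p(\sigma_x,v_{x'})$ and $\xi'=p'(v_x,\sigma_{x'})$. Choose $u_*\in[\tilde\sigma',\tilde\sigma'+\delta]\subset J$ such that $\Psi(\tilde\sigma,u_*)\leqslant T_2^2/\delta$. The Sobolev inequality on $J$ also gives $\|Y(\tilde\sigma,u_*)\one_\Lambda\|_{\HS}\leqslant CT_1$.

Since $Y$ is symmetric,
\[
\langle\tilde\varphi',r\tilde\varphi\rangle=\langle(H-E)\tilde\varphi',Y\tilde\varphi\rangle-\langle Y\tilde\varphi',(H-E)\tilde\varphi\rangle.
\]
Evaluate this at $(v_x,v_{x'})=(\tilde\sigma,u_*)$ and insert (\ref{twosite}). By (\ref{good}) and admissibility, we get
\[
|\tau|\,\big|\langle\tilde\varphi,Ye_x\rangle-\langle\tilde\varphi',Ye_{x'}\rangle\big|\leqslant C\delta^{-1/2}T_2+C\delta T_1.
\]
Replacing $\tilde\varphi,\tilde\varphi'$ by $\varphi_x,\varphi_{x'}$ changes the two inner products by at most $C\gamma T_1$. Also $\langle\varphi_x,Xe_x\rangle=x_1$, $\langle\varphi_{x'},Xe_{x'}\rangle=x'_1$ and $x'_1-x_1\geqslant\ell$. Therefore
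\[
\ell\leqslant(p-p')(\tilde\sigma,u_*)+C\gamma T_1+Ce^{(2A_0+1)\ell}T_2.
\]

We now move from $(\tilde\sigma,u_*)$ to $(\tilde\sigma,\sigma_{x'})$, and from there to $(\sigma_x,\sigma_{x'})$. Both segments have length at most $2\gamma$. By the Cauchy--Schwarz inequality, $p$ and $p'$ change along them by at most $C\gamma^{1/2}T_1$. Hence, on $\mathcal G$,
\begin{equation}\label{pathwise}
\ell\leqslant\xi-\xi'+\zeta+\zeta'+C\gamma^{1/2}T_1+Ce^{(2A_0+1)\ell}T_2,
\end{equation}
where
\[
\zeta=|p(\sigma_x,\sigma_{x'})-p(\sigma_x,v_{x'})|,\qquad\zeta'=|p'(\sigma_x,\sigma_{x'})-p'(v_x,\sigma_{x'})|.
\]

\textit{The cost of reaching resonance.} Let $a\leqslant a_*$. On $\{\eta\vee\eta'\leqslant a\}$, the segment defining $\zeta$ lies in $J$ and has length at most $a$. We apply the Cauchy--Schwarz inequality and bound the term of the selected pair by a sum over all pairs:
\[
\zeta^2\leqslant B^2a\sum_{x,x'}\one_{\{|v_x-\sigma_x|\leqslant a,\ |v_{x'}-\sigma_{x'}|\leqslant a\}}\,\one_J(\sigma_x)\int_J\|(\partial_{x'}g)(\sigma_x,u)e_x\|^2\,du.
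\]
In each summand, only the first indicator depends on $v_x$ and $v_{x'}$. Its average over these two variables is at most $Ca^2$. So Lemma \ref{pinning} gives
\[
\mathbf E[\zeta^2;\ \eta\vee\eta'\leqslant a]\leqslant Ca^3\sum_{x\in Q}\sum_{x'}\E\|(\partial_{x'}g)e_x\|^2\leqslant Ca^3\ell^d\|g\|_1^2.
\]
Split the range of $\eta\vee\eta'$ at the points $\min\{2^k\ell^{-d},a_*\}$, $k\geqslant0$. By the Cauchy--Schwarz inequality and Lemma \ref{selection},
\begin{equation}\label{cost}
\mathbf E[\zeta;\mathcal G]\leqslant C\ell^{-d}\|g\|_1\sum_{k\geqslant0}2^{3k/2}e^{-c2^k}\leqslant C\ell^{-d}\|g\|_1.
\end{equation}
The same bound holds for $\zeta'$.

Finally, (\ref{stationary}) gives
\[
\mathbf E[\xi-\xi';\mathcal G]=-\mathbf E[\xi-\xi';\mathcal G^c]\leqslant C\ell^{d/2}e^{-cm}\|g\|_0.
\]
We integrate (\ref{pathwise}) over $\mathcal G$, which has probability at least $1/2$, and use (\ref{errors}) and (\ref{cost}). The result is
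\[
\frac\ell2\leqslant C\ell^{-d}\|g\|_1+\ell^Ce^{-c\sqrt\ell}(1+\|g\|_1)+\ell^Ce^{(2A_0+1)\ell}\|r\|_0.
\]
For large $\ell$ we have $\ell^Ce^{-c\sqrt\ell}\leqslant\ell^{-d}$, and the proposition follows with $A=2A_0+2$.
\end{proof}

It remains to choose the length $\ell$.

\begin{proof}[Proof of Theorem \ref{main}]
The limit exists by Proposition \ref{reduction}.

\textit{Upper bound.} Take $g$ from Proposition \ref{upper} with $\ell=\lceil C_1\log\frac1\eps\rceil$, where $C_1$ is so large that $\|j+\LL g\|_0\leqslant C\eps$. Proposition \ref{reduction} (1) gives $\sqrt{D(\eps)}\leqslant C\sqrt\eps\,\ell^{d+1}$.

\textit{Lower bound.} Let $\ell$ be the largest perfect square with $e^{A\ell}\leqslant\eps^{-1/4}$. For small $\eps$, it is comparable to $\log\frac1\eps$. We apply Proposition \ref{lower} to the matrix $g$ of Proposition \ref{reduction} (2) and obtain
\[
\ell\leqslant C\left(\ell^{-d}+\eps^{1/4}\right)\sqrt{D(\eps)/\eps}.
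\]
Since $\eps^{1/4}\leqslant\ell^{-d}$ for small $\eps$, we conclude that $D(\eps)\geqslant c\,\eps\,\ell^{2d+2}$.
\end{proof}

\begin{rem}
Letting $\ell\to\infty$ in Proposition \ref{lower} shows that no operator $X+g$, with $g\in\K_1$ real symmetric, commutes with $H$. By Proposition \ref{reduction} (1), such an operator would give $D(\eps)=O(\eps)$, the analogue of the weak noise law of \cite{Sc}. Theorem \ref{main} determines the order of $D(\eps)$. We do not prove that $D(\eps)/(\eps(\log\frac1\eps)^{2d+2})$ converges.
\end{rem}

\end{document}
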